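\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{{\mathbb S}^{d-1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand{\ad}{\operatorname{ad}_A}

\begin{document}
\title{Sharp low frequency estimates and wave tails\\ for asymptotically euclidean Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a metric on $\R^d$, $d\ge3$, which tends to the flat one like $|x|^{-\rho}$, with any $\rho>0$. We find the optimal bound near $\zeta=0$, with optimal weights, for every derivative of $(-\Delta_G-\zeta^2)^{-1}$. The first singularity has order $d-2$ in even dimension and $d-2+\rho$ in odd dimension. In odd dimension, low frequency waves therefore decay locally like $t^{1-d-\rho}$. This rate is sharp, and we express the leading term through the Ricci curvature on the sphere of radius $t/2$.
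\end{abstract}

\section{Introduction and results}

We work on $\R^d$, $d\geq 3$, and write $S^\mu$ for the class of smooth functions with $\partial^\alpha a=O(\scal x^{\mu-|\alpha|})$ for all $\alpha$. Consider a riemannian metric whose matrix $G$ satisfies
\begin{equation}\label{hyp}
G-I\in S^{-\rho}\qquad\text{for some }\rho>0.
\end{equation}
Its Laplacian $\Delta_G$ is self-adjoint for the measure $d_Gx=\det G^{1/2}dx$. We study the resolvent of $-\Delta_G$ at the bottom of the spectrum. Unlabelled norms are $L^2$ or $L^2\to L^2$ norms.

Bouclet \cite{Bo} estimated $(-\Delta_G-z)^{-n}$ near $z=0$ for $n\le (d+1)/2$, both between Lebesgue spaces and with weights $\scal x^{-\nu}$, $\nu>2n$. After the almost sharp decay estimates of Bony and H\"afner \cite{BH1}, Bouclet and Burq \cite{BB} proved the weighted bound $|z|^{\min(0,d/2-n)}$ for all $n$ and $\nu>n$, with a logarithm if $n=d/2$. They deduced that waves decay locally like $t^{1-d}$. Royer \cite{Ro} then identified the leading term of the resolvent.

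The rate $t^{1-d}$ is optimal in even dimension. In odd dimension the flat resolvent is smooth in $\zeta=z^{1/2}$ and flat waves have no tail. Bouclet and Burq list as an open problem whether a fast decay survives under (\ref{hyp}). Several partial answers are known. Bony and H\"afner \cite{BH2} obtain $t^{-\mu}$ for $\mu<\rho-2$, or $\mu<\rho-1$ if $d=3$. Fahs and Royer \cite{FR} improve on $t^{1-d}$ by comparison with the flat problem; to our knowledge their gain is any power less than $\min(\rho,1)$. For $d=3$, and for more general stationary space-times, the rate $t^{-2-\rho}$ was found by Tataru \cite{Ta} and Morgan \cite{Mo} for integer $\rho$, under structural assumptions at infinity, and by Morgan and Wunsch \cite{MW}, up to $t^\epsilon$, for non integer $\rho>1$. For coefficients having expansions in powers of $1/|x|$, leading terms are computed in \cite{GHS,Hi,LO}.

We give the sharp answer for all $d\geq3$ and $\rho>0$, assuming only (\ref{hyp}). Set
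\[
\gamma=\begin{cases}d-2&\text{if $d$ is even,}\\ d-2+\rho&\text{if $d$ is odd.}\end{cases}
\]
Call $(d,\rho)$ \emph{exceptional} if $d$ and $\rho$ are odd integers with $3\le\rho\le d-2$. For $0<\lambda\le1$ let
\[
\Omega_k(\lambda)=\begin{cases}\log(2/\lambda)&\text{if $k=\gamma$ and $(d,\rho)$ is not exceptional,}\\
\lambda^{\min(0,\gamma-k)}&\text{otherwise.}\end{cases}
\]

\begin{theo}\label{thA}
Let $k\ge0$ be an integer, and let $\nu>k+\frac12$, $\nu\ge1$. Then
\begin{equation}\label{main}
\big\|\scal x^{-\nu}\,\partial_\zeta^k(-\Delta_G-\zeta^2)^{-1}\scal x^{-\nu}\big\|\le C\,\Omega_k(|\zeta|),
\qquad \operatorname{Im}\zeta>0,\ |\zeta|\le1 .
\end{equation}
For every $d$ and $\rho$ there is a metric satisfying (\ref{hyp}) such that, for all $k\ge\gamma$, the left hand side is not $o(\Omega_k(|\zeta|))$ as $\zeta\to0$.
\end{theo}

Both conditions on $\nu$ are necessary for the flat metric: the kernel has size $|x-y|^{k-(d-1)/2}$ at infinity for real $\zeta\ne0$, and is a multiple of $|x-y|^{2-d}$ for $k=\zeta=0$. For $k=0$ see \cite{BR}. The estimates of \cite{BB} correspond to $\gamma=d-2$ and $\nu>k+1$. Thus in even dimension we improve the weight, and in odd dimension both the weight and the exponent.

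For $d$ odd, Taylor's formula turns (\ref{main}) into an expansion of every power of the resolvent. There are operators $B_j$ such that, with weights $\scal x^{-\nu}$ and $\nu$ large,
\[
(-\Delta_G-z)^{-n}=\sum_{0\le j<\gamma}\binom{j/2}{n-1}z^{\frac j2-n+1}B_j+O\big(|z|^{\frac{d+\rho}2-n}\big).
\]
The remainder carries a factor $|\log|z||$ if $\rho$ is an integer and $(d,\rho)$ is not exceptional.

We also extend the Lebesgue space estimates of \cite{Bo} to all powers. Let $D=-i\nabla$, and let $A=(x\cdot D+D\cdot x)/2$, so that $e^{i\tau A}u(x)=e^{d\tau/2}u(e^\tau x)$.

\begin{theo}\label{thB}
Let $0<\kappa<2/d$, $n\ge1$ and $1\le p\le2\le q\le\infty$. Assume $\frac d2(\frac1p-\frac1q)\le n$, with strict inequality if $p=1$ or $q=\infty$. Then, for $z\notin[0,\infty)$ with $\operatorname{Re}z\le1$,
\[
\big\|(\kappa A+i)^{-n}(-\Delta_G-z)^{-n}(\kappa A-i)^{-n}\big\|_{L^p\to L^q}\le C|z|^{\frac d2(\frac1p-\frac1q)-n}.
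\]
\end{theo}

The estimates of \cite[Theorem 1.1]{Bo} are cases of this one with $n\le(d+1)/2$ and $p=q'$. For $n=d/2$, the exponent $-2d/q$ obtained there becomes $-d/q$.

\medskip
We turn to the wave equation. Let $S(t)=\sin(t\sqrt{-\Delta_G})/\sqrt{-\Delta_G}$. Fix a real $\chi\in C_0^\infty(\R)$ equal to $1$ near $0$, and let $K(t,x,y)$ be the kernel of $\chi(-\Delta_G)S(t)$ with respect to $d_Gy$. For $d$ even, set
\[
\Theta(t)=(-1)^{\frac d2-1}(2\pi)^{-d}|\Sp|\,(d-2)!\;t^{1-d}.
\]
For $d$ odd, let $\operatorname{Ric}$ be the Ricci tensor of $G$ and set
\[
\mathcal M(r)=r^2\int_{\Sp}\operatorname{Ric}_{r\omega}(\omega,\omega)\,d\omega,\qquad
Q(\beta)=\prod_{j=1}^{(d-3)/2}(\beta-2j)(\beta+2j+1),
\]
\[
\Theta(t)=\frac{\pi}{(4\pi)^d}\,r^{1-d}\,Q(r\partial_r)\mathcal M(r)\Big|_{r=t/2}.
\]
In both cases $\Theta$ is a symbol of order $-1-\gamma$ on $[1,\infty)$.

\begin{theo}\label{thC}
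There is $\sigma>0$ such that, for all $\epsilon>0$ and $k\ge0$,
\begin{align}
|\partial_t^kK(t,x,y)|&\le C\,t^{-1-\gamma-k},\label{K1}\\
|K(t,x,y)-\Theta(t)|&\le C\,t^{-1-\gamma}\Big(\frac{1+|x|+|y|}t\Big)^\sigma,\label{K2}
\end{align}
in the region $t\ge1$, $|x|+|y|\le(1-\epsilon)t$.
\end{theo}

For $d=3$, the tail $\Theta(t)$ is $1/(16\pi)$ times the mean of the radial Ricci curvature over the sphere $|x|=t/2$. We make no attempt to optimize $\sigma$.

\begin{theo}\label{thD}
For $k\ge0$ and $\nu=1+\gamma+k$,
\begin{equation}\label{led}
\big\|\scal x^{-\nu}\chi(-\Delta_G)\,\partial_t^kS(t)\scal x^{-\nu}\big\|\le C\scal t^{-1-\gamma-k}.
\end{equation}
If the geodesic flow is non trapping, then also
\begin{align*}
\big\|\scal x^{-1-\gamma}S(t)\scal x^{-1-\gamma}\big\|_{L^2\to H^1}&\le C\scal t^{-1-\gamma},\\
\big\|\scal x^{-2-\gamma}\cos(t\sqrt{-\Delta_G})\scal x^{-2-\gamma}\big\|&\le C\scal t^{-2-\gamma}.
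\end{align*}
In the class (\ref{hyp}), neither the rates nor the weights can be improved.
\end{theo}

The proof starts from Theorem \ref{thC}. At time $t$ we cut the perturbation at a radius $R$ equal to a small multiple of $t$. In odd dimension, the inner part contributes an arbitrarily high power of $1/t$. We show this with a smoothed version of an identity from the Lax--Phillips theory \cite{LP}. The outer part has size $t^{-\rho}$, but a direct use of Duhamel's formula would lose derivatives. Instead we magnify it to a fixed small size, prove propagation estimates uniformly along the resulting family of operators, and interpolate with respect to the parameter of the family. This justifies the first Born approximation with no loss.

The propagation estimates follow the method of Hunziker, Sigal and Soffer \cite{HSS}, which was applied at low frequency in \cite{BH1}. That tails should be given by the first Born term, and that this term may vanish for odd integer decay rates, was predicted for radial potentials in \cite{CLSY}; see also \cite{BCR}.

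\section{Model operators}

A \emph{coefficient} is a pair $c=(m,a)$, where $m$ is a real function and $a$ a real symmetric matrix function, both bounded above and below by positive constants. We associate with it the self-adjoint operator on $L^2(dx)$
\[
P_c=m^{-1}D\cdot aD\,m^{-1},\qquad \|\sqrt{P_c}\,u\|=\|a^{1/2}\nabla(m^{-1}u)\|.
\]
Let $c_0=(1,I)$ and $c_G=(\det G^{1/4},\det G^{1/2}G^{-1})$. Then $P:=P_{c_G}=-m\Delta_Gm^{-1}$, so weighted $L^2$ estimates for $P$ and $-\Delta_G$ are equivalent.

Fix an even $\varphi_0\in C_0^\infty(-2,2)$, with values in $[0,1]$ and equal to $1$ on $[-1,1]$. Put $\varphi(\xi)=\varphi_0(\xi)-\varphi_0(2\xi)$. For $R\ge1$ define
\[
c_R=c_0+\varphi_0(2|x|/R)(c_G-c_0),\qquad h_R=R^\rho(c_G-c_R).
\]
Thus $c_R=c_0$ for $|x|\ge R$, $h_R=0$ for $|x|\le R/2$, and $(h_R)$ is bounded in $S^0$. Our models are the elements of
\[
\mathcal C(s_0)=\{c_G\}\cup\big\{c'+sh_R\ :\ R\ge1,\ c'\in\{c_0,c_R\},\ |s|\le s_0\big\}.
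\]
For $s_0$ small they are uniformly elliptic, bounded in $S^0$, and satisfy
\begin{equation}\label{close}
|c-c_0|\le C(\scal x^{-\rho}+s_0),
\end{equation}
with $C$ independent of $s_0$. For $c_G$ and $c_R$, (\ref{close}) holds with $s_0=0$.

We write $\rho_1=\min(\rho,1)$ and $|f|_n=\max_{j\le n}\|\scal\xi^nf^{(j)}\|_{L^\infty}$.

\begin{lemm}\label{smooth}
Let $f\in\mathcal S(\R)$ be even and $\lambda>0$. The map $\Phi(c)=f(\sqrt{P_c}/\lambda)$ is smooth from the set of coefficients, with the $L^\infty$ norm, to $\mathcal L(L^2)$. Moreover:
\begin{enumerate}
\item $\|d^l\Phi(c)\|\le C_l|f|_{n_l}$ for all $l\geq0$;
\item under (\ref{close}), $\|d^l\Phi(c)-d^l\Phi(c_0)\|\le C(\lambda^{\rho_1}+s_0)|f|_{n_2}$ for $l=0,1$;
\item $\Phi(c)-\Phi(c_0)$ is compact if $c-c_0$ tends to $0$ at infinity.
\end{enumerate}
The integers $n_l$ depend only on $l$. The constants depend on $c$ only through its upper and lower bounds and the constant in (\ref{close}), and not on $\lambda$ or $f$.
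\end{lemm}

\begin{proof}
After a dilation we may take $\lambda=1$, and (\ref{close}) gives $|c-c_0|\le C(\lambda^{\rho_1}|x|^{-\rho_1}+s_0)$, with the original $\lambda$. The operator $E_c=D\cdot aD+m^2:H^1\to H^{-1}$ is polynomial in $c$ and has a uniformly bounded inverse. Hence $X_c=E_c^{-1}m:L^2\to H^1$ and $B_c=(P_c+1)^{-1}=mX_c$ are smooth in $c$, with bounded derivatives, and
\begin{equation}\label{dB}
dB_c(\dot m,\dot a)=\dot mX_c+X_c^*\dot m-X_c^*(D\cdot\dot aD+2m\dot m)X_c .
\end{equation}
Let $\delta=\lambda^{\rho_1}+s_0$. By Hardy's inequality, multiplication by $c-c_0$ is $O(\delta)$ from $H^1$ to $L^2$ and from $L^2$ to $H^{-1}$. Since $X_{c_0}$ maps $L^2$ to $H^2$,
\[
X_c-X_{c_0}=E_c^{-1}\big(m-1-(E_c-E_{c_0})X_{c_0}\big)=O(\delta):L^2\to H^1 .
\]
So $B_c-B_{c_0}$ and, by (\ref{dB}), $dB_c-dB_{c_0}$ are $O(\delta)$. If $c-c_0$ tends to $0$ at infinity, these multiplications are compact, and so is $B_c-B_{c_0}$.

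The function $g(y)=f(\sqrt{1/y-1})$ is smooth on $[0,1]$. It has an extension in $C_0^\infty(-1,2)$ depending linearly and continuously on $f$, and $\Phi(c)=\frac1{2\pi}\int\hat g(\tau)e^{i\tau B_c}d\tau$. On self-adjoint operators, the $l$-th derivative of $B\mapsto e^{i\tau B}$ is bounded by $|\tau|^l$. The three statements follow.
\end{proof}

We will pass from $L^2$ bounds to pointwise bounds with the following standard estimate.

\begin{lemm}\label{ell}
There are $\alpha\in(0,1)$ and $C$ such that, for every ball $B$, of any radius $\varrho$, and every smooth $u$,
\[
\sup_{\frac12B}|u|+\varrho^\alpha[u]_{C^\alpha(\frac12B)}\le C\varrho^{-d/2}\sum_{j=0}^d\varrho^{2j}\|\Delta_G^ju\|_{L^2(B)} .
\]
\end{lemm}

\begin{proof}
Only ellipticity is used, so we may take $\varrho=1$. The Green function of $D\cdot aD$ is $O(|x-y|^{2-d})$ \cite{LSW}, and solutions of the homogeneous equation are locally bounded by their $L^2$ norm \cite[Theorem 8.17]{GT}. Thus $v\in L^2$ and $\Delta_Gv\in L^p$ on a ball give $v\in L^q$ on a smaller one, if $1/p-1/q\le1/d$. By iteration we control $\Delta_Gu$ in $L^d(\frac34B)$. The De Giorgi--Nash estimate \cite[Theorem 8.24]{GT} then applies.
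\end{proof}

We also recall the Landau--Kolmogorov inequality. For a smooth function $Z$ on a fixed compact interval, with values in a Banach space,
\begin{equation}\label{LK}
\|Z^{(l)}\|_{C^0}\le C\|Z\|_{C^0}^{1-l/J}\|Z\|_{C^J}^{l/J},\qquad 0\le l\le J.
\end{equation}

\section{Propagation estimates}

Let $\one_r$ be the characteristic function of $\{|x|<r\}$, and let $\Pi_r=\one(|A|\le r)$. This section is devoted to the following result.

\begin{prop}\label{MV}
Let $0<\epsilon\le1/2$. There are $s_0,\lambda_0>0$ such that, for $c\in\mathcal C(s_0)$, $0<\lambda\le\lambda_0$, $|t|\ge1/\lambda$ and all $N$,
\begin{align}
\big\|\one_{r_1}e^{-it\sqrt{P_c}}f(\sqrt{P_c}/\lambda)\one_{r_2}\big\|&\le C_N|\lambda t|^{-N}&&\text{if } r_1+r_2\le(1-\epsilon)|t|,\label{MV1}\\
\big\|\Pi_re^{-it\sqrt{P_c}}f(\sqrt{P_c}/\lambda)\Pi_r\big\|&\le C_N|\lambda t|^{-N}&&\text{if } r\le|\lambda t|/8,\label{MV2}
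\end{align}
uniformly for $f$ in a bounded set of smooth functions supported in $[1/2,2]$. For $c=c_G$, one may take $\lambda_0$ arbitrarily large.
\end{prop}

We set $H=\sqrt{P_c}/\lambda$, $L=\lambda t$ and $\delta=\epsilon/23$. Functions on $(0,\infty)$ are extended evenly.

\subsection{Commutators}
Say that a family of operators $B$ is \emph{regular} if $B(\tau)=e^{-i\tau A}Be^{i\tau A}$ is smooth in norm, and it and each of its derivatives are uniformly bounded. Then $B^{(j)}(0)=i^j\ad^jB$, where $\ad B=[B,A]$. With $c^\tau(x)=c(e^{-\tau}x)$ we have
\[
e^{-i\tau A}P_ce^{i\tau A}=e^{2\tau}P_{c^\tau}=P_{(m^\tau,\,e^{2\tau}a^\tau)}.
\]
Since all $(x\cdot\nabla)^jc$ are bounded, Lemma \ref{smooth} shows that $f(H)$ is regular, uniformly in $c\in\mathcal C(s_0)$ and $\lambda$.

Let $B$ be regular, let $w$ be real with $w'\in C_0^\infty$, and let $\tilde A=(A-b)/L$ with $b\in\R$, $L\geq1$. Fourier inversion for $w$ and Taylor's formula in $Be^{i\tau A}=e^{i\tau A}B(\tau)$ give, uniformly in $b$,
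\begin{equation}\label{exp}
[B,w(\tilde A)]=\sum_{1\le j<N}\frac{L^{-j}}{j!}w^{(j)}(\tilde A)\ad^jB+O(L^{-N}).
\end{equation}
The same holds for $B^*$. Therefore, if $\Pi$ is the spectral projection of $\tilde A$ on a set containing $\operatorname{supp}w$,
\begin{equation}\label{loc}
[B,w(\tilde A)]=\Pi\,[B,w(\tilde A)]\,\Pi+O(L^{-\infty})=\Pi\,O(L^{-1})\,\Pi+O(L^{-\infty}).
\end{equation}

Let $T=f_0(H)$, where $f_0\in C_0^\infty(0,\infty)$ is real and $f_0(\xi)=\xi$ on $[1/2,2]$.

\begin{lemm}\label{Mou}
The Mourre estimate
\begin{equation}\label{mourre}
\one_I(H)\,i[T,A]\,\one_I(H)\ge(1-2\delta)\one_I(H)
\end{equation}
holds with $I=(1-\delta,1+\delta)$ for all $c\in\mathcal C(s_0)$, if $s_0$ and $\lambda$ are small. For $c=c_G$ and any $\lambda>0$, it holds on some smaller open interval $I\ni1$.
\end{lemm}

\begin{proof}
We have $i[T,A]=Hf_0'(H)+Z'(0)$, where $Z(\tau)=f_0(\sqrt{P_{c^\tau}}/\lambda)-f_0(|D|/\lambda)$. By Lemma \ref{smooth}, $Z=O(\lambda^{\rho_1}+s_0)$ and $Z$ is bounded in $C^2$ on $[-1,1]$. So $Z'(0)$ is small by (\ref{LK}), which gives the first statement. For $c=c_G$, all $Z(\tau)$ are compact, hence so is $Z'(0)$. As $P$ has no positive eigenvalue \cite{KT}, $Z'(0)\one_I(H)$ tends to $0$ in norm when $I$ shrinks to $\{1\}$.
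\end{proof}

\subsection{Minimal velocity}
In the next two lemmas we assume (\ref{mourre}), with $\lambda$ bounded above and $L$ large. The function $f$ stays in a bounded subset of $C_0^\infty(I)$, and $\tilde f\in C_0^\infty(I)$, $0\le\tilde f\le1$, equals $1$ on its support.

\begin{lemm}\label{HSS}
Uniformly in $b\in\R$,
\[
\one\big(A\le b+(1-3\delta)L\big)\,e^{-iLH}f(H)\,\one(A\ge b)=O(L^{-\infty}).
\]
\end{lemm}

\begin{proof}
Let $\|v\|=1$. For $0\le s\le L$, put $u(s)=e^{-isT}f(H)\one(A\ge b)v$ and $A_s=(A-b-(1-2\delta)s)/L$. Let $e(\beta)=\sup_s\|\one(A_s\le-\beta)u(s)\|^2$. We must show that $e(\delta)=O(L^{-\infty})$. This follows by iterating
\begin{equation}\label{it}
e(\beta')\le CL^{-1}e(\beta)+O(L^{-\infty}),\qquad0<\beta<\beta'.
\end{equation}
To prove (\ref{it}), take a real $w_0\in C_0^\infty(-\beta',-\beta)$ with $\int w_0^2=1$, and set $w(y)=\int_y^\infty w_0^2$. With $\Pi=\one(A_s\le-\beta)$, (\ref{exp}) and (\ref{loc}) give
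\[
i[T,w(A_s)]=-L^{-1}w_0(A_s)\,i[T,A]\,w_0(A_s)+\Pi\,O(L^{-2})\,\Pi+O(L^{-\infty}).
\]
Writing $u_0=w_0(A_s)u$, we obtain
\[
\frac d{ds}\big(w(A_s)u,u\big)\le-L^{-1}\big((i[T,A]-1+2\delta)u_0,u_0\big)+CL^{-2}e(\beta)+O(L^{-\infty}).
\]
Now $\|u_0\|\le Ce(\beta)^{1/2}$, and $u_0-\tilde f(H)u_0=[w_0(A_s),\tilde f(H)]u$ has norm at most $CL^{-1}e(\beta)^{1/2}+O(L^{-\infty})$. Applying (\ref{mourre}) to $\tilde f(H)u_0$, we see that the derivative is at most $CL^{-2}e(\beta)+O(L^{-\infty})$. At $s=0$, $w(A_0)u(0)=O(L^{-\infty})$ by (\ref{loc}). Integration in $s$ gives (\ref{it}).
\end{proof}

\begin{lemm}\label{conv}
If $s_0$ is small enough, then uniformly in $0\le r\le t$,
\[
\one\big(|A|\ge\lambda r+10\delta L\big)f(H)\one_r=O(L^{-\infty}).
\]
\end{lemm}

\begin{proof}
Let $u=f(H)\one_rv$ with $\|v\|=1$, and now set $e(\beta)=\|\one(|A|\ge\lambda r+\beta L)u\|$. It suffices again to prove (\ref{it}), for $9\delta\le\beta<\beta'$. Take $w$ equal to $0$ for $|y|\le r/t+\beta$ and to $1$ for $|y|\ge r/t+\beta'$. Let $u_1=w(A/L)u$ and $u_2=\tilde f(H)u_1$. By (\ref{loc}),
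\begin{equation}\label{u12}
\|u_1-u_2\|\le CL^{-1}e(\beta)+O(L^{-\infty}).
\end{equation}
Write $f(H)$ and $\tilde f(H)$ as integrals of $\cos(\tau H)$, and $1-w(A/L)$ as an integral of the dilations $e^{i\tau A/L}$. Up to $O(L^{-\infty})$ we may restrict to $|\tau|\le L^{1/2}$. By finite speed of propagation, $u_2$ is then $O(L^{-\infty})$ outside $\{|x|\le r+3\delta t\}$. So $u_2=\vartheta u_2+O(L^{-\infty})$ for a cutoff $0\le\vartheta\le1$ supported in $\{|x|\le r+4\delta t\}$, with $x\cdot\nabla\vartheta$ bounded.

By (\ref{close}), $m|a^{-1/2}x|\le r+5\delta t$ on $\operatorname{supp}\vartheta$, if $s_0$ is small and $L$, hence $t$, is large. Since $A\vartheta u_2=\vartheta m\,x\cdot D(m^{-1}u_2)+O(1)u_2$ and $\|\sqrt{P_c}u_2\|\le(1+\delta)\lambda\|u_2\|$, we get
\[
\|A\vartheta u_2\|\le\big((1+\delta)(\lambda r+5\delta L)+C\big)\|u_2\|\le(\lambda r+8\delta L)\|u_2\|.
\]
But $u_1$ lies in the range of $\one(|A|\ge\lambda r+9\delta L)$, and $\lambda r\le L$. Hence
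\[
\|u_1\|\le\frac{\|A\vartheta u_2\|}{\lambda r+9\delta L}+\|u_1-\vartheta u_2\|
\le\frac{1+8\delta}{1+9\delta}\|u_1\|+\|u_1-u_2\|+O(L^{-\infty}).
\]
We absorb the first term, and conclude by (\ref{u12}) and $e(\beta')\le\|u_1\|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{MV}]
By taking adjoints we may assume $t>0$, and only large $\lambda t$ needs a proof. Split $f$ by a finite partition of unity and, in each piece, change $\lambda$ by a factor in $[1/2,2]$. By Lemma \ref{Mou}, we are reduced to the setting of the last two lemmas. For $c=c_G$ and $\lambda$ in a compact subset of $(0,\infty)$, we use finitely many of the intervals given by the second part of Lemma \ref{Mou}.

Estimate (\ref{MV2}) follows from Lemma \ref{HSS} with $b=-r$, as $2r\le L/2$. For (\ref{MV1}), write $f=\tilde ff\tilde f$. By Lemma \ref{conv} for $\tilde f$, we may insert $\one(A\le\lambda r_1+10\delta L)$ to the left of $e^{-iLH}f(H)$, and $\one(A\ge-\lambda r_2-10\delta L)$ to its right. Lemma \ref{HSS} applies because $\lambda(r_1+r_2)+20\delta L\le(1-3\delta)L$.
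\end{proof}

\section{The wave kernel}

Let $S_c(t)=\sin(t\sqrt{P_c})/\sqrt{P_c}$, $W_c(t)=\chi(P_c)S_c(t)$ and $W=W_{c_G}$. The kernel of $W(t)$ with respect to $dy$ is $m(x)K(t,x,y)m(y)$. Fix $\epsilon$ and $k$, and take $s_0,\lambda_0$ from Proposition \ref{MV}. For $t$ large and $r_1+r_2\le(1-\epsilon)t$, we study
\[
F(c)=t^{k-1}\,\one_{r_1}\,\partial_t^kW_c(t)\,\one_{r_2}.
\]
By the last sentence of Proposition \ref{MV}, changing $\chi$ away from $0$ changes $F(c_G)$ by $O(t^{-\infty})$. In estimating $F$, we may thus assume that $\chi(\xi^2)=0$ for $|\xi|\ge\lambda_0/2$.

\subsection{Small perturbations}

\begin{prop}\label{small}
Uniformly in $t,r_1,r_2$, $R\ge1$, $c'\in\{c_0,c_R\}$ and $|s|\le s_0$,
\begin{align}
\|F(c_G)\|+\|\partial_s^lF(c'+sh_R)\|&\le C_l,\qquad l\ge0,\label{F1}\\
\|F(c_G)-F(c_0)\|+\|dF(c_R)h_R-dF(c_0)h_R\|&\le Ct^{-\rho_1/2}.\label{F2}
\end{align}
\end{prop}

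\begin{proof}
Let $\lambda_j=2^j/t$. We have $F=\sum_{j\ge0}F_j$, where $F_j(c)=\one_{r_1}g_j(\sqrt{P_c}/\lambda_j)\one_{r_2}$ and
\begin{equation}\label{gj}
g_j(\xi)=(2^j\xi)^{k-1}\sin(2^j\xi+k\pi/2)\,\chi(\lambda_j^2\xi^2)\,\varphi(\xi),
\end{equation}
with $\varphi_0$ in place of $\varphi$ if $j=0$. Only the terms with $\lambda_j\le\lambda_0$ occur. Proposition \ref{MV}, or the spectral theorem if $j=0$, gives $\|F_j(c)\|\le C_N2^{-Nj}$ on $\mathcal C(s_0)$.

The $g_j$ are even and $|g_j|_n\le C2^{(n+k)j}$. By Lemma \ref{smooth}, $\|\partial_s^lF_j(c'+sh_R)\|\le C2^{(n_l+k)j}$ for every $l$. Interpolating by (\ref{LK}) on $[-s_0,s_0]$, we find
\[
\|\partial_s^lF_j(c'+sh_R)\|\le C_{l,N}2^{-Nj},
\]
and (\ref{F1}) follows. The $j$-th term of each difference in (\ref{F2}) is thus $O(2^{-Nj})$. By item 2 of Lemma \ref{smooth}, it is also $O(t^{-\rho_1}2^{(n_2+k+1)j})$. We sum the geometric means of these two bounds.
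\end{proof}

\subsection{Compactly supported perturbations}

\begin{prop}\label{inner}
Let $d$ be odd. For every $M$ there is $\eta\in(0,1/4)$ such that $F(c_R)=O(t^{-M})$ for $R=\eta t$.
\end{prop}

\begin{proof}
\emph{Step 1: an exact identity.} Let $U$ and $U_0$ be the wave groups of $P_{c_R}$ and $-\Delta$, acting on smooth compactly supported Cauchy data. We claim that, if $t_1\ge r_1$, $t_2\ge r_2$ and $s_1,\dots,s_J>2R$, then
\begin{equation}\label{LPid}
\one_{r_1}U(t_1)\prod_{j=1}^JU(s_j)\;U(t_2)\one_{r_2}
=\one_{r_1}U(t_1)\prod_{j=1}^J\big(U(s_j)-U_0(s_j)\big)\,U(t_2)\one_{r_2}
\end{equation}
on such data supported in $\{|x|<r_2\}$.

Expand the right hand side and consider a term containing a factor $U_0(s_j)$. It describes a wave $u(t',x)$ governed by one or the other equation on successive time intervals. So $(\partial_{t'}^2-\Delta)u$ is supported in $\{|x|\le R\}$, and vanishes during an interval $(\tau,\tau+s_j)$ with $\tau\ge r_2$. Let $v$ be the free wave equal to $u$ on this interval. By Duhamel's formula and the strong Huygens principle, $v=0$ for $|x|<t'-\tau-R$. For $t'\ge\tau+s_j$, $v$ thus vanishes near $\{|x|\le R\}$ and solves both equations. Hence $u=v$ from then on. The final time is at least $\tau+2R+r_1$, so the final data vanish on $\{|x|<r_1\}$. This proves (\ref{LPid}).

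\emph{Step 2: smoothing in time.} Let $\lambda=t^{\delta-1}$, where now $\delta=\rho_1/(2n_2+4)$. Choose an integer $M'\ge M/\delta$ and a real even $\theta\in C_0^\infty(-1,1)$ with $\hat\theta(\xi)=1+O(\xi^{M'})$. Set
\[
V(s)=\int\theta(\tau)U(s+\tau/\lambda)\,d\tau=\hat\theta(H)U(s),\qquad H=\sqrt{P_{c_R}}/\lambda,
\]
and define $V_0$ likewise. We let these operators act on $(u,\lambda^{-1}\partial_tu)\in L^2\oplus L^2$. For $0\le s\le t$, the entries of $V(s)$ are of the form $f(H)$, with $f$ even and $|f|_n\le C(\lambda t)^{n+1}$. For $3R\le t$, Lemma \ref{smooth} gives
\[
\|V(3R)-V_0(3R)\|\le C\lambda^{\rho_1}(\lambda t)^{n_2+1}\le Ct^{-\rho_1/2}.
\]
Take $\eta=\epsilon/(6J)$. We can then write $t=t_1+3JR+t_2$ with $t_i\ge r_i+\epsilon t/4$. Since $1/\lambda=o(t)$, we may average (\ref{LPid}) in each time variable, and obtain
\[
\one_{r_1}V(t_1)V(3R)^JV(t_2)\one_{r_2}=\one_{r_1}V(t_1)\big(V(3R)-V_0(3R)\big)^JV(t_2)\one_{r_2}.
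\]
Differentiate $k$ times in $t_1$, all other parameters being fixed, and take the upper right entry. For $J$ large enough, this yields
\begin{equation}\label{moll}
t^{k-1}\big\|\one_{r_1}\hat\theta(H)^{J+2}\,\partial_t^kS_{c_R}(t)\,\one_{r_2}\big\|\le Ct^{\delta(k+1)-J\rho_1/2}\le Ct^{-M}.
\end{equation}

\emph{Step 3: removing the smoothing.} With $\chi=\chi(P_{c_R})$, write
\[
\chi-\hat\theta(H)^{J+2}=\chi\big(1-\hat\theta(H)^{J+2}\big)-(1-\chi)\hat\theta(H)^{J+2}.
\]
The last term contributes $O(\lambda^\infty)$, since $\hat\theta\in\mathcal S$. The other one multiplies $g_j(\xi)$ in (\ref{gj}) by $1-\hat\theta(2^jt^{-\delta}\xi)^{J+2}$. On $\operatorname{supp}g_j$, this factor and all its derivatives are $O((2^jt^{-\delta})^{M'})$. By Proposition \ref{MV}, the contribution is $\sum_jO(2^{-j}t^{-\delta M'})=O(t^{-M})$. With (\ref{moll}), this completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thC}}
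Suppose first that $d$ is odd. Take $R=\eta t$ from Proposition \ref{inner}, with $M=\rho+1$. We have $c_G=c_R+R^{-\rho}h_R$, and $R^{-\rho}\le s_0$ for $t$ large. Taylor's formula and Proposition \ref{small} give
\begin{align}
F(c_G)&=F(c_R)+R^{-\rho}dF(c_R)h_R+O(t^{-2\rho})\nonumber\\
&=R^{-\rho}dF(c_0)h_R+O(t^{-\rho-\rho_1/2}).\label{born}
\end{align}
In particular $F(c_G)=O(t^{-\rho})$. If $d$ is even, we just use (\ref{F1}). In both cases, for all $k$ and $\epsilon$,
\begin{equation}\label{L2}
\|\one_{r_1}\partial_t^kW(t)\one_{r_2}\|\le Ct^{d-1-\gamma-k},\qquad r_1+r_2\le(1-\epsilon)t .
\end{equation}
This holds for all $t\ge1$, being trivial for bounded $t$.

The kernel $K$ is smooth and symmetric, and $\Delta_{G,x}K=\Delta_{G,y}K=\partial_t^2K$. Apply Lemma \ref{ell} on balls of radius $\epsilon t/4$, using (\ref{L2}) with $\epsilon/2$. A first application, in $x$, bounds $\partial_t^kK(t,x,\cdot)$ and its H\"older quotients in $L^2$ of such a ball. A second one, in $y$, gives (\ref{K1}) and, by symmetry,
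\begin{equation}\label{hol}
|K(t,x,y)-K(t,0,0)|\le Ct^{-1-\gamma}\big((|x|+|y|)/t\big)^\alpha,\qquad|x|+|y|\le(1-\epsilon)t.
\end{equation}

It remains to show that $K(t,0,0)=\Theta(t)+O(t^{-1-\gamma-\sigma})$. Let $\varrho=t^{1-\rho_1/(4d)}$. Let $\phi\ge0$ be smooth, radial and supported in $\{|x|<\varrho\}$, with $\int\phi=1$ and $\phi\le C\varrho^{-d}$. Since $\int m\phi=1+O(\varrho^{-\rho_1})$, (\ref{hol}) gives
\begin{equation}\label{av}
(W(t)\phi,\phi)=K(t,0,0)+O(t^{-1-\gamma-\sigma})
\end{equation}
for some $\sigma>0$. We also have $\|\phi\|^2\le Ct^{-d+\rho_1/4}$. We now use $F$ with $k=0$ and $r_1=r_2=t/4$.

If $d$ is even, (\ref{F2}) shows that the left hand side of (\ref{av}) differs from its flat counterpart by $O(t^{1-d-\rho_1/4})$. We conclude by applying (\ref{av}) to the flat metric, for which
\[
K(t,0,0)=(2\pi)^{-d}|\Sp|\int_0^\infty\chi(\xi^2)\xi^{d-2}\sin(t\xi)\,d\xi=\Theta(t)+O(t^{-\infty}).
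\]
If $d$ is odd, (\ref{born}) gives, with $h=c_G-c_R$,
\[
(W(t)\phi,\phi)=\partial_s\big(W_{c_0+sh}(t)\phi,\phi\big)\big|_{s=0}+O(t^{-1-\gamma-\rho_1/4}).
\]
The first term on the right involves only the flat propagator. By Proposition \ref{app} in the appendix, it equals $\Theta(t)+O(t^{-1-\gamma}(\varrho/t+t^{-\rho}))$. This proves (\ref{K2}). \qed

\section{Resolvent estimates}

\subsection{Smoothing estimates}
From now on $H=\sqrt P/\lambda$, with $\lambda$ bounded above, and $f$ is as in Proposition \ref{MV}.

\begin{lemm}\label{kato}
For $r\ge1$,
\[
\int_\R\|\Pi_re^{-isH}f(H)u\|^2ds\le Cr\|u\|^2,\qquad\int_\R\|\one_rW(t)u\|^2dt\le Cr^3\|u\|^2.
\]
\end{lemm}

\begin{proof}
By the $TT^*$ argument, the first constant is at most $\int\|\Pi_re^{-isH}|f|^2(H)\Pi_r\|\,ds$. This is $O(r)$ by (\ref{MV2}). In the same way, (\ref{MV1}) gives
\[
\int_\R\|\one_re^{\pm it\sqrt P}f(H)u\|^2dt\le Cr\|u\|^2\qquad\text{if }\lambda r\ge1.
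\]
If $\lambda r\le1$, Lemma \ref{ell} gives $\|\one_rv\|\le C(\lambda r)^{d/2}\sum_{j\le d}\|\one_{2/\lambda}H^{2j}v\|$, so the constant becomes $C(\lambda r)^d/\lambda$. As $d\geq3$, it is at most $C\lambda^2r^3$ in both cases.

Each dyadic piece $W(t)\varphi(\sqrt P/\lambda)$ is a sum of two terms $\lambda^{-1}e^{\pm it\sqrt P}f(H)$, and so satisfies the second estimate. The pieces are almost orthogonal both in $u$ and in $L^2(dt)$, since their time frequencies lie in $\lambda/2\le|\tau|\le2\lambda$. We may therefore sum them.
\end{proof}

\subsection{Proof of Theorem \ref{thA}}
Take $\chi=1$ on $[-2,2]$. Then $(1-\chi(P))(P-\zeta^2)^{-1}$ is holomorphic near $\{|\zeta|\le1\}$, and
\begin{equation}\label{lap}
\partial_\zeta^k\,\chi(P)(P-\zeta^2)^{-1}=\int_0^\infty(it)^ke^{it\zeta}W(t)\,dt .
\end{equation}
Let $\pi_1=\one_1$ and $\pi_r=\one_r-\one_{r/2}$ for $r=2,4,8,\dots$ We estimate (\ref{lap}) between $\pi_r$ and $\pi_R$. Its kernel being symmetric, we may assume $r\le R$. Split the integral into two parts, with the factors $\varphi_0(t/4R)$ and $1-\varphi_0(t/4R)$. By Lemma \ref{kato} and the Cauchy--Schwarz inequality, the first part has norm at most
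\begin{equation}\label{block}
Cr^{3/2}R^{k+1/2}.
\end{equation}
After multiplication by $(rR)^{-\nu}$, these bounds are summable if $k\ge1$, since $\nu>k+\frac12\ge\frac32$. If $k=0$, they are at most $C(r/R)^{1/2}$ and Schur's test applies.

By (\ref{K1}), the kernel of the second part has the form $\int e^{it\zeta}b(t)\,dt$, where $b$ is supported in $\{t\ge4R\}$ and $|b^{(j)}|\le C_jt^{k-1-\gamma-j}$, uniformly in $x,y,r,R$. If $k<\gamma$, the kernel is $O(R^{k-\gamma})$. The operator norm is then $O((rR)^{d/2}R^{k-\gamma})$, which is bounded by (\ref{block}) because $\gamma\ge d-2$.

If $k\ge\gamma$, then $\nu>d-\frac32\ge\frac d2$, so it suffices to bound the kernel by $C\Omega_k(|\zeta|)$. Repeated integration by parts gives
\[
\int e^{it\zeta}b(t)\big(1-\varphi_0(|\zeta|t)\big)dt=O(|\zeta|^{\gamma-k}).
\]
The rest is $O(\int_1^{2/|\zeta|}t^{k-1-\gamma}dt)$. This is the required bound, unless $k=\gamma$ and $(d,\rho)$ is exceptional. In that case we use (\ref{K2}) to replace $K$ by $\Theta$ in this last integral, with an error $O(1)$. Here $Q(-\rho)=0$, so
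\[
t^\gamma\Theta(t)=t^{\rho-1}(t\partial_t+\rho)y=(t^\rho y)'
\]
for a symbol $y$ of order $-\rho$. As $t^\rho y$ is bounded, one integration by parts shows that the integral is $O(1)$. This proves (\ref{main}).

For the optimality, we choose a metric such that
\begin{equation}\label{ex}
\Theta(t)=\operatorname{Re}\big(C_0t^{-1-\gamma+i\tau}\big)+O(t^{-1-\gamma-\rho}),\qquad C_0\ne0,
\end{equation}
where $\tau=1$ in the exceptional case, while $\tau=0$ and $C_0$ is real otherwise. If $d$ is even, any metric will do. If $d$ is odd, take in polar coordinates
\begin{equation}\label{exm}
G=(1+u(r))\,dr^2+r^2d\omega^2,\qquad u(r)=\tfrac12(1-\varphi_0(r))\operatorname{Re}r^{-\rho+i\tau}.
\end{equation}
By (\ref{ric}), we get (\ref{ex}) with $C_0$ a non zero multiple of $Q(-\rho+i\tau)\ne0$.

Let $v\in C_0^\infty$ be real with $\int mv=1$. By (\ref{K2}), $(W(t)v,v)=\Theta(t)+O(t^{-1-\gamma-\sigma})$. We insert this in (\ref{lap}) at $\zeta=i\lambda$ and let $\lambda\downarrow0$. Up to the factor $i^k$, the matrix element equals
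\[
\begin{array}{ll}
\lambda^{\gamma-k}\big(\operatorname{Re}(C_0\Gamma(k-\gamma+i\tau)\lambda^{-i\tau})+o(1)\big)&\text{if }k>\gamma,\\[2pt]
C_0\log(1/\lambda)+O(1)&\text{if }k=\gamma,\ \tau=0,\\[2pt]
\operatorname{Re}(C_0\Gamma(i)\lambda^{-i})+\text{const}+o(1)&\text{if }k=\gamma,\ \tau=1.
\end{array}
\]
None of these is $o(\Omega_k(\lambda))$, even after adding the holomorphic part. \qed

\subsection{Proof of Theorem \ref{thB}}
Since $\kappa<2/d$, the operators $(\kappa A\pm i)^{-1}=\mp i\int_0^\infty e^{-\tau}e^{\pm i\tau\kappa A}d\tau$ are bounded on every $L^p$. Let $\lambda=|z|^{1/2}$. If $|\arg z|\le\pi/4$, then $\lambda\le2$, and we take $f\in C_0^\infty(1/2,2)$ equal to $1$ near $1$. Otherwise we take $f=0$.

For $n'+n''=n$, the spectral theorem gives
\[
(1-f(H))(P-z)^{-n}=(P+\lambda^2)^{-n'}\,O_{\mathcal L(L^2)}(1)\,(P+\lambda^2)^{-n''}.
\]
By the Gaussian upper bound for $e^{-tP}$ \cite{Da} and the Sobolev inequality,
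\[
\|(P+\lambda^2)^{-n'}\|_{L^2\to L^q}\le C\lambda^{d(\frac12-\frac1q)-2n'}\qquad\text{if }2n'\ge d(\tfrac12-\tfrac1q),
\]
the inequality being strict if $q=\infty$. With the dual estimate, this settles the part $1-f(H)$.

For the other part, write $f(H)(P-z)^{-n}=\lambda^{-2n}Z$, where $Z=f_1(H)(H-\zeta)^{-n}$. Here $\zeta^2=z/\lambda^2$, $\operatorname{Re}\zeta>0$, and $f_1(\xi)=f(\xi)(\xi+\zeta)^{-n}$. According to the sign of $\operatorname{Im}\zeta$,
\[
Z=\frac{i^n}{(n-1)!}\int_0^{\pm\infty}s^{n-1}e^{is\zeta}e^{-isH}f_1(H)\,ds .
\]
For $1\le r\le R$, we use Lemma \ref{kato} on $|s|\le8R$ and (\ref{MV2}) on $|s|\ge8R$. This gives $\|\Pi_rZ\Pi_R\|\le Cr^{1/2}R^{n-1/2}$, and the same for $Z^*$. By dyadic summation, $(\kappa A+i)^{-n}Z(\kappa A-i)^{-n}$ is uniformly bounded on $L^2$.

Let $\tilde f\in C_0^\infty(0,\infty)$ be real and equal to $1$ on $\operatorname{supp}f$, and let $Y_\pm=m^{\pm1}\tilde f(H)$. The operator to be estimated is $\lambda^{-2n}(\kappa A+i)^{-n}Y_-ZY_+^*(\kappa A-i)^{-n}$, and
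\[
(\kappa A+i)^{-n}Y_\pm=\sum_{j=0}^n\binom nj\kappa^j(\kappa A+i)^{-j}(\ad^jY_\pm)(\kappa A+i)^{-n}.
\]
So it suffices to prove that $\|\ad^jY_\pm\|_{L^2\to L^q}\le C\lambda^{d(1/2-1/q)}$ for all $q\in[2,\infty]$. By the Leibniz rule we need only consider $Y_-$. The case $q=2$ holds since $Y_-$ is regular, so by interpolation we may take $q=\infty$.

Conjugate by a dilation to make $\lambda=1$. By Lemma \ref{ell}, $Y_-(\tau)=e^{-i\tau A}Y_-e^{i\tau A}$ is bounded from $L^2$ to $C^\alpha$, uniformly for $|\tau|\le1$. Let $(\Lambda_l)_{l\geq0}$ be the Littlewood--Paley projections. In $\mathcal L(L^2,L^\infty)$, $\Lambda_lY_-(\tau)$ is $O(2^{-l\alpha})$, and all its $\tau$-derivatives are $O(2^{ld/2})$ by Bernstein's inequality. By (\ref{LK}) with $J$ large, each derivative is $O(2^{-l\alpha/2})$. Summing over $l$ completes the proof. \qed

\section{Local energy decay}

\begin{proof}[Proof of Theorem \ref{thD}]
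We may assume $t\ge1$. Since $\nu\ge d-1>d/2$, (\ref{K1}) gives (\ref{led}) for $\one_{t/4}\partial_t^kW(t)\one_{t/4}$. In the remaining terms, one of the weights is $O(t^{-\nu})$. What is left is bounded, because $\scal x^{-1}\partial_t^kW(t)$ and its adjoint are uniformly bounded; for $k=0$ this is Hardy's inequality. This proves (\ref{led}).

If the flow is non trapping and $\chi=1$ on a large enough interval, \cite[Theorem 5]{BH1} states that
\begin{equation}\label{hf}
\big\|\scal x^{-\nu}e^{it\sqrt P}(1-\chi(P))\scal x^{-\nu}\big\|\le C\scal t^{-\nu}\qquad\text{for all }\nu\ge0,\ t\in\R.
\end{equation}
With (\ref{led}) for $k=1$, this gives the estimate for the cosine. For $S(t)$, we use in addition that $\scal x^{-\nu}\psi(P)\scal x^\nu$ maps $L^2$ to $H^1$ if $\psi$ is smooth and equal to $0$ or to $\xi^{-1/2}$ for large $\xi$ (see \cite[Section 6.3]{Bo}).

For a metric satisfying (\ref{ex}), and $v$ as in the proof of Theorem \ref{thA}, $(W(t)v,v)$ is not $o(t^{-1-\gamma})$. By integration from infinity, its $k$-th derivative is not $o(t^{-1-\gamma-k})$. The flat metric and (\ref{exm}) are non trapping, being radial with spheres of increasing area. For them the high frequencies contribute $O(t^{-\infty})$, by (\ref{hf}). So all the rates are optimal. Finally, $\|\partial_t^kW(t)v\|$ does not tend to $0$, while $\partial_t^kW(t)v$ is $O(t^{-\infty})$ outside $\{|x|\le Ct\}$ by finite speed of propagation. The same holds without $\chi$. So a weight $\scal x^{-\nu}$ cannot produce a decay faster than $t^{-\nu}$.
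\end{proof}

\appendix
\section{The first Born term}

Here $d$ is odd, $R=\eta t$ with $\eta<1/4$ fixed, and $h=c_G-c_R=(\dot m,\dot a)$.

\begin{prop}\label{app}
Let $\phi\ge0$ be smooth, radial and supported in $\{|x|<\varrho\}$, with $\int\phi=1$ and $1\le\varrho<R/2$. Then
\[
\partial_s\big(W_{c_0+sh}(t)\phi,\phi\big)\big|_{s=0}=\Theta(t)+O\big(t^{1-d-\rho}(\varrho/t+t^{-\rho})\big).
\]
\end{prop}

\begin{proof}
\emph{Reduction to a radial integral.} We keep $h$ and $\phi$ fixed and call the time variable $t'$. By Duhamel's formula, applied twice,
\[
(S_{c_0+sh}(t')\phi,\phi)=(S_{c_0}(t')\phi,\phi)+s\,b(t')+O(s^2\scal{t'}^5),
\]
with $b$ odd, continuous and of polynomial growth. We may thus take Laplace transforms and convolutions in $t'$ before differentiating in $s$. Let $\mu>0$ and $v=(\mu^2-\Delta)^{-1}\phi$. Since $\Delta v=\mu^2v$ on $\operatorname{supp}h$, differentiating the resolvent gives
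\[
\int_0^\infty e^{-\mu t'}b(t')\,dt'=-\int\big(2\mu^2\dot m\,v^2+\dot a\nabla v\cdot\nabla v\big)dx .
\]
Let $\psi(\tau)=\int\phi(\tau,x')dx'$, an even probability density supported in $[-\varrho,\varrho]$. By the mean value property for $\mu^2-\Delta$, on $\operatorname{supp}h$ we have
\[
v(x)=g(|x|)\int e^{-\mu\tau}\psi(\tau)\,d\tau,\qquad g(r)=(2\pi)^{-\frac d2}(\mu/r)^{\frac d2-1}\mathrm K_{\frac d2-1}(\mu r),
\]
where $\mathrm K$ is the modified Bessel function. Set
\[
X(r)=2\int_{\Sp}\dot m(r\omega)\,d\omega,\qquad Y(r)=\int_{\Sp}\dot a(r\omega)\omega\cdot\omega\,d\omega,\qquad\mathcal D=r\partial_r .
\]
As $d$ is odd, $\mu^2g^2r^{d-1}$ and $(g')^2r^{d-1}$ are products of $r^{1-d}e^{-2\mu r}$ and polynomials in $\mu r$. Integration by parts therefore yields polynomials $p_1,p_2$, depending only on $d$, such that
\begin{equation}\label{radial}
-\int_0^\infty\big(\mu^2Xg^2+Y(g')^2\big)r^{d-1}dr=\int_0^\infty e^{-\mu t'}\Theta_h(t')\,dt',
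\end{equation}
where $\Theta_h(2r)=r^{1-d}(p_1(\mathcal D)X+p_2(\mathcal D)Y)$. This function vanishes on $(0,R]$, and $\Theta_h'=O(R^{-d-\rho})$. Extending it as an odd function, we get $b=\psi*\psi*\Theta_h$. Moreover $W_c=\psi_0*S_c$, where $\psi_0\in\mathcal S$ has Fourier transform $\chi(\xi^2)$. The quantity to be computed is thus
\begin{equation}\label{conv3}
\psi_0*\psi*\psi*\Theta_h(t)=\Theta_h(t)+O(\varrho\,t^{-d-\rho}).
\end{equation}

\emph{The polynomials.} Identity (\ref{radial}) also holds for $X=X_0r^\beta$ and $Y=Y_0r^\beta$ with $\beta$ large, and this determines $p_1,p_2$. We use $g'=-(2\pi)^{-d/2}\mu^{d/2}r^{1-d/2}\mathrm K_{d/2}(\mu r)$ and \cite[6.576.4]{GR}, in the form
\[
\int_0^\infty r^{\beta+1}\mathrm K_\ell(r)^2dr=\frac{\sqrt\pi}4\,
\frac{\Gamma(\frac\beta2+1)\Gamma(\frac\beta2+1+\ell)\Gamma(\frac\beta2+1-\ell)}{\Gamma(\frac{\beta+3}2)}.
\]
The left hand side of (\ref{radial}) is then
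\[
-\frac{\sqrt\pi\,\mu^{d-2-\beta}}{8(2\pi)^d}\,
\frac{\Gamma(\frac\beta2+1)\Gamma(\frac{\beta+d}2)\Gamma(\frac{\beta-d}2+1)}{\Gamma(\frac{\beta+3}2)}
\big((\beta-d+2)X_0+(\beta+d)Y_0\big).
\]
Now $\mu^{d-2-\beta}$ is the Laplace transform of $(t')^{\beta+1-d}/\Gamma(\beta+2-d)$. The duplication formula and the identity
\[
\frac{\Gamma(\frac\beta2+1)\,\Gamma(\frac{\beta+d}2)}{\Gamma(\frac{\beta+3-d}2)\,\Gamma(\frac{\beta+3}2)}=2^{2-d}\beta\,Q(\beta)
\]
lead to
\begin{equation}\label{Th}
\Theta_h(2r)=-\frac{\pi}{2(4\pi)^d}\,r^{1-d}\,Q(\mathcal D)\,\mathcal D\big((\mathcal D-d+2)X+(\mathcal D+d)Y\big).
\end{equation}

\emph{The curvature.} Write the average of $G-I$ over all rotations as $u(r)dr^2+2w(r)r^2d\omega^2$, and let $\equiv$ denote equality modulo $S^{-2\rho}$. Up to such an error, $\mathcal M$ is linear in $G-I$. It is invariant under rotations, so it may be computed on the averaged metric. For a metric $ds^2+\varsigma(s)^2d\omega^2$ one has $\operatorname{Ric}(\partial_s,\partial_s)=-(d-1)\varsigma_{ss}/\varsigma$, and here $\varsigma_s\equiv1-u/2+(rw)'$. Hence
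\begin{equation}\label{ric}
\mathcal M\equiv(d-1)|\Sp|\;\mathcal D\big(u/2-(rw)'\big).
\end{equation}
For $|x|\ge R$ we have $h=c_G-c_0$. There $2\dot m\equiv\frac12\operatorname{tr}(G-I)$ and $\dot a\equiv2\dot m\,I-(G-I)$, so
\[
X\equiv|\Sp|\big((d-1)w+u/2\big),\qquad Y\equiv|\Sp|\big((d-1)w-u/2\big).
\]
It follows that $\mathcal D((\mathcal D-d+2)X+(\mathcal D+d)Y)\equiv-2\mathcal M$ for $r>R$. Since $t/2>R$, (\ref{Th}) gives $\Theta_h(t)=\Theta(t)+O(t^{1-d-2\rho})$. We conclude by (\ref{conv3}).
\end{proof}

\end{document}
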